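\documentclass[10pt]{memoir}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{palatino}
\usepackage{geometry}

\title{Exponentially Small Eigenvalues of the Hodge Laplacian on Finite Covers of a Hyperbolic Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{as}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\rose}{\mathcal{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}
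\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\CAT}{CAT}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed hyperbolic $n$-manifold which is either three-dimensional, or arithmetic of simplest type with $n\geq 3$. We construct finite covers of $M$ whose smallest eigenvalue on coexact $p$-forms is exponentially small in the volume for all $1\leq p\leq n-2$, while the spectral gap on functions stays bounded below. Hence the polynomial lower bound proposed by Lipnowski and Stern fails in every dimension $n\geq 3$, and their exponential lower bound is optimal. The polynomial bound fails even in a cofinal tower of regular covers. As an application we show that every closed hyperbolic three-manifold has a tower of covers, with injectivity radius tending to infinity, whose second homology is not spanned by surfaces of polynomially bounded genus. This answers the strong form of a question of Bergeron, \c{S}eng\"un and Venkatesh.
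\end{abstract}

\tableofcontents*

\chapter{Introduction}

The spectral gap of the finite covers $M'$ of a closed manifold $M$ is well understood in the case of functions. It is governed by the Schreier graph of the cover (\cite{Brooks}), and it is at least a constant multiple of $\vol(M')^{-2}$. Much less is known in the case of differential forms. There, very small eigenvalues are one of the two main obstacles to proving growth of torsion in homology by the Cheeger--M\"uller theorem. The other is the presence of very complicated cycles (\cite{BV}, \cite{BSV}). The goal of this paper is to show that both occur, at an exponential rate, among the covers of a single hyperbolic manifold.

For a closed Riemannian $n$-manifold $M'$ and $0\leq p\leq n-1$, let
$$\mu_p(M')=\text{the smallest eigenvalue of the Hodge Laplacian on coexact $p$-forms}.$$
Thus $\mu_0$ is the usual spectral gap, and for $1\leq p\leq n-1$ the first positive eigenvalue on $p$-forms is $\min(\mu_{p-1},\mu_p)$.

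Suppose that $M$ is closed and hyperbolic. Lipnowski and Stern \cite{LS} proved that all finite covers $M'$ of $M$ satisfy
\begin{equation}\label{eqExp}
\mu_1(M')\geq e^{-C\vol(M')},
\end{equation}
where $C$ depends only on $M$. Their work started as an attempt to prove the much stronger estimate
\begin{equation}\label{eqPoly}
\mu_1(M')\gg_M \vol(M')^{-C}.
\end{equation}
For $n>3$, where $\HH^n$ itself has a spectral gap on one-forms, they put forward \eqref{eqPoly} as plausible for arbitrary finite covers\footnote{See \cite[Remark 8.4]{LS}. We use the numbering of the arXiv versions of \cite{LS} and \cite{BSV}.}.

On the side of cycles, Bergeron, \c{S}eng\"un and Venkatesh \cite{BSV} conjectured that, in the \emph{congruence} covers of an arithmetic hyperbolic three-manifold, $H_2$ is spanned by surfaces whose genus is polynomial in the volume. In the introduction to \cite{BSV} they asked for hyperbolic three-manifolds, with injectivity radius bounded below, which violate every such bound, preferably forming a sequence that converges to $\HH^3$ in the sense of Benjamini and Schramm.

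The closest earlier examples are three-dimensional. Brock and Dunfield \cite{BD} found manifolds with exponentially large Thurston norm, and Rudd \cite{Rudd} found manifolds with exponentially small $\mu_1$, in both cases with injectivity radius bounded below. These families are built by gluing with high powers of a pseudo-Anosov map, rather than as covers of one manifold. For examples in the opposite direction, with $\mu_1$ bounded below, see \cite{AAGLZ} and \cite{LL}.

Now let $M$ be any closed hyperbolic three-manifold, or any closed arithmetic hyperbolic $n$-manifold of simplest type with $n\geq3$. Our main result (see Theorem~\ref{thmMain}) gives a constant $\kappa>0$ and connected finite covers $M_N$ of $M$, with volume tending to infinity, such that
$$\mu_0(M_N)\geq\kappa,\qquad \mu_p(M_N)\leq e^{-\kappa\vol(M_N)}\quad\text{for all }1\leq p\leq n-2.$$
In the same degrees, every set of integral classes spanning $H^p(M_N,\RR)$ contains a class of harmonic norm at least $e^{\kappa\vol(M_N)}$. Taking $p=1$ we obtain:

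\begin{cor*}
The bound \eqref{eqPoly} is false in every dimension $n\geq3$. For each $M$ as above, \eqref{eqExp} is optimal up to the value of $C$.
\end{cor*}

In \S\ref{secScl} we show that the manifolds $M_N$ contain null-homologous geodesics of bounded length and exponentially large stable commutator length.

Torsion growth is usually studied in cofinal towers, and we treat these in Chapter~\ref{chTowers}. There is a cofinal tower of \emph{regular} covers of $M$ in which $\mu_p\leq\exp(-\vol^{\delta})$ for some $\delta>0$ (see Theorem~\ref{thmRegular}). We also answer the question of \cite{BSV} in its strong form:

\begin{cor*}
Let $M$ be a closed hyperbolic three-manifold and let $\psi$ be any positive function tending to infinity. Then $M$ has a tower of finite covers $M^{(i)}$, of volume $V_i$ and with injectivity radius tending to infinity, such that every family of closed connected oriented surfaces spanning $H_2(M^{(i)},\RR)$ contains a surface of genus at least $\exp(V_i/\psi(V_i))$.
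\end{cor*}

In particular the congruence hypothesis cannot be dropped from the conjecture of \cite{BSV}, even when $M$ is arithmetic.

The proofs work by twisting with finite-dimensional representations of a free group. We find a finite cover $M_0$ of $M$ which retracts, up to homotopy, onto a wedge of branched manifolds and circles. After twisting, the top boundary map of each branched manifold contains the operator
$$T=1-a+b-c,$$
where $a,b,c$ are three \emph{arbitrary} permutations of a finite set. This reduces the problem to linear algebra (see Theorem~\ref{thmReduction}).

The combination of a branched complex with a virtual retraction was used by Sun \cite{Sun}, and later by Chu and Groves \cite{CGr}, to produce torsion in homology. Retractions are used in \cite{LS} to compare the one-form spectra of a manifold and a totally geodesic submanifold. The new features here are the branched manifolds that realize $T$ in every degree, and the choice of the permutations.

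\chapter{Prerequisite Material}

In this chapter we collect the known results that we need, and derive one standard estimate.

\section{The manifolds under consideration}

Let $K$ be a totally real number field with ring of integers $\OO_K$. Let $q$ be a quadratic form over $K$ which has signature $(n,1)$ at one real place and is positive definite at the others. The elements of $\mathrm{O}(q,\OO_K)$ that preserve the hyperboloid model of $\HH^n$ form a lattice. By Godement's criterion, it is cocompact exactly when $q$ is anisotropic over $K$ (see \cite{Morris}). A lattice commensurable with one of these is called \emph{arithmetic of simplest type}. Torsion-free cocompact examples exist in every dimension.

The following is in effect throughout the paper.

\begin{as}\label{asM}
$M=\Gamma\backslash\HH^n$ is a closed hyperbolic manifold, $n\geq3$, and either $n=3$ or $\Gamma$ is arithmetic of simplest type.
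\end{as}

\section{Quasiconvex subgroups and retractions}

A subgroup of $\Gamma$ is quasiconvex if and only if it is convex cocompact. The group $\Gamma$ is virtually compact special. This is due to Agol \cite{Agol} for $n=3$, and to Bergeron, Haglund and Wise \cite{BHW} for groups of simplest type. Together with the canonical retraction of Haglund and Wise \cite[Sections 6 and 7]{HW}, this gives the following.

\begin{thm}\label{thmRetract}
There is a subgroup $\Gamma_1$ of finite index in $\Gamma$ such that every quasiconvex subgroup of $\Gamma_1$ is a retract of a finite index subgroup of $\Gamma_1$.
\end{thm}

The property passes to finite index subgroups of $\Gamma_1$, so we take $\Gamma_1$ to be orientation preserving. A retract of a residually finite group is closed in the profinite topology. Hence quasiconvex subgroups of $\Gamma_1$ are separable.

We will produce quasiconvex subgroups with the next lemma. By a \emph{local isometry} we mean a map that is locally an isometric embedding.

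\begin{lem}\label{lemLocIso}\cite[II.4.14]{BH}
A local isometry $X'\to X$ of compact connected locally $\CAT(-1)$ length spaces lifts to an isometric embedding of the universal covers. Hence it embeds $\pi_1X'$ as a quasiconvex subgroup of $\pi_1X$.
\end{lem}

\section{Periods of differential forms}

Simplicial chains and cochains have complex coefficients unless we say otherwise. We write $\|z\|_1$ for the sum of the absolute values of the coefficients of a chain, and $\|v\|_\infty$ for the largest absolute value of a cochain on a simplex. The \emph{harmonic norm} $\|\phi\|_2$ of a cohomology class $\phi$ is the $L^2$-norm of its harmonic representative.

\begin{lem}\label{lemPeriods}
Let $M_0$ be a closed Riemannian $n$-manifold with a smooth triangulation, and let $1\leq p\leq n-1$. There is a constant $C$ such that the following hold in every finite cover $M'$ of $M_0$, equipped with the lifted metric and triangulation.

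(1) If $z$ is a simplicial $p$-boundary and $v$ is a $p$-cochain, then
$$|v(z)|\leq C\,\|z\|_1\,\|\delta v\|_\infty\left(1+\sqrt{\frac{\vol(M')}{\mu_p(M')}}\right).$$

(2) If $z$ is a simplicial $p$-cycle and $\phi\in H^p(M',\RR)$, then $|\phi(z)|\leq C\|z\|_1\|\phi\|_2$.
\end{lem}

\begin{proof}
The interior $L^s$ estimate for the elliptic operator $d+d^*$, with $s>n$, and the Sobolev embedding theorem give
\begin{equation}\label{eqElliptic}
\|\eta\|_\infty\leq C\left(\|\eta\|_2+\|d\eta\|_\infty+\|d^*\eta\|_\infty\right)
\end{equation}
for all smooth forms $\eta$ on $M'$. The constant is independent of $M'$, because the estimate is applied only on lifts of finitely many balls in $M_0$. Applying \eqref{eqElliptic} to the harmonic representative of $\phi$ proves (2).

For (1), let $W$ be Whitney's map from cochains to smooth forms \cite[Chapter IV, \S27]{Whitney}. It satisfies $dWv=W\delta v$ and $\int_zWv=v(z)$. It is defined locally from a partition of unity, which we lift from $M_0$. Therefore
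\begin{equation}\label{eqWhitney}
\|dWv\|_\infty\leq C\|\delta v\|_\infty .
\end{equation}
Write $Wv=\beta+\eta$ with $\beta$ closed and $\eta$ coexact. Since $z$ is a boundary, $v(z)=\int_z\eta$, and so $|v(z)|\leq C\|z\|_1\|\eta\|_\infty$. Moreover $d^*\eta=0$, $d\eta=dWv$, and
$$\mu_p(M')\,\|\eta\|_2^2\leq\|d\eta\|_2^2\leq\vol(M')\,\|d\eta\|_\infty^2 .$$
Now (1) follows from \eqref{eqElliptic} and \eqref{eqWhitney}.
\end{proof}

Coexact eigenforms pull back to coexact eigenforms. Thus $\mu_p$ cannot increase on passing to a finite cover.

\chapter{Branched Manifolds}\label{chBranched}

In this chapter we construct the complex onto which a finite cover of $M$ will retract.

\section{Crossings}

\begin{defn}
Let $k\geq2$. A \emph{$k$-dimensional crossing} is a space $X=A_1\cup_\Sigma A_2$. Here $A_1$ and $A_2$ are closed connected orientable hyperbolic $k$-manifolds, and $\Sigma$ is a closed connected orientable $(k-1)$-manifold, embedded isometrically as a totally geodesic hypersurface in each of them. A subgroup of $\Gamma$, or a lattice commensurable with $\Gamma$, \emph{contains} $X$ if it has a convex cocompact subgroup isomorphic to $\pi_1X$.
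\end{defn}

A crossing is locally $\CAT(-1)$ by the gluing theorem \cite[II.11]{BH}.

\begin{lem}\label{lemComm}
If a cocompact lattice contains a $k$-dimensional crossing, then so does every subgroup $\Gamma'$ of finite index.
\end{lem}

\begin{proof}
Choose a base point in $\Sigma$. For $j=1,2$, the cover of $A_j$ defined by $\pi_1A_j\cap\Gamma'$ contains the cover of $\Sigma$ defined by $\pi_1\Sigma\cap\Gamma'$. Glue the two covers along it. The result is a crossing which maps to $X$ by a local isometry, and its fundamental group maps into $\Gamma'$. Apply Lemma~\ref{lemLocIso}.
\end{proof}

\begin{prop}\label{propCrossing}
The group $\Gamma_1$ contains a $k$-dimensional crossing for each $2\leq k\leq n-1$.
\end{prop}

We treat the two alternatives of Assumption~\ref{asM} separately.

\subsection{Case One: $n=3$}

We use the following theorem of Sun \cite[\S1.2 and \S4]{Sun}, for the manifold $\Gamma_1\backslash\HH^3$. \emph{For each $l\geq2$ there is a compact connected orientable surface $S$, of negative Euler characteristic and with two boundary circles, such that the complex $X_l$ obtained by dividing each boundary circle by a rotation of order $l$ admits a $\pi_1$-injective map to the manifold.}

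Take $l=4$. The group $\pi_1X_4$ is obtained from $\pi_1S$ by adjoining a fourth root of each of the two boundary loops. Define $\pi_1X_4\to\ZZ/4\ZZ$ by sending $\pi_1S$ to $0$ and both roots to $1$. The corresponding cover $B$ is homeomorphic to four copies $S_1,\dots,S_4$ of $S$ with their boundaries identified. Give $S$ a hyperbolic metric with geodesic boundary. Let $A_1=S_1\cup S_2$ and $A_2=S_3\cup S_4$, and glue these two closed orientable surfaces along the first boundary circle only. We obtain a crossing $X$ and a local isometry $X\to B$. Hence $\pi_1X$ embeds in $\Gamma_1$.

By the tameness and covering theorems (\cite{AgolT}, \cite{CG}, \cite{Canary}), a finitely generated subgroup of $\Gamma_1$ is either convex cocompact or virtually the fundamental group of a closed fiber surface. The second possibility is excluded, since $\pi_1X$ contains the closed surface group $\pi_1A_1$ with infinite index. \qed

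\subsection{Case Two: $\Gamma$ is of simplest type}

By Lemma~\ref{lemComm} we may replace $\Gamma$ by any commensurable lattice. So assume that $q$ is diagonal in the basis $e_0,\dots,e_n$, with $e_0$ the timelike vector, and that $\Gamma$ is a torsion-free principal congruence subgroup whose level does not divide $2$. All elements of $\Gamma$ then have determinant one. Consider the subspaces
\begin{align*}
H_0&=\HH^n\cap\langle e_0,\dots,e_{k-1}\rangle,\\
H_1&=\HH^n\cap\langle e_0,\dots,e_{k-1},e_k\rangle,\\
H_2&=\HH^n\cap\langle e_0,\dots,e_{k-1},e_{k+1}\rangle .
\end{align*}
The spaces $H_1$ and $H_2$ meet orthogonally along $H_0$. Let $G_j$ be the subgroup of $\Gamma$ fixing each basis vector that does not appear in the definition of $H_j$. Then $G_0=G_1\cap G_2$. The group $G_j$ is a congruence subgroup for a subform of $q$, which is again anisotropic. So it acts freely and cocompactly on $H_j$, and it preserves orientation.

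Fix a large number $\ell$. Since $G_0$ is cocompact on $H_0$, the elements $g\in G_1\setminus G_0$ with $d(gH_0,H_0)<\ell$ form finitely many double cosets $G_0gG_0$. Each representative satisfies $ge_k\neq e_k$. Choose a non-zero ideal $\mathfrak b$ of $\OO_K$ such that $ge_k\not\equiv e_k \pmod{\mathfrak b}$ for all of them, and set
$$G_1'=\{\,g\in G_1\mid ge_k\equiv e_k \ (\mathrm{mod}\ \mathfrak b)\,\}.$$
This is a finite index subgroup of $G_1$ containing $G_0$, and $d(gH_0,H_0)\geq\ell$ for all $g\in G_1'\setminus G_0$. Define $G_2'$ in the same way, using $e_{k+1}$. Then $\Sigma=G_0\backslash H_0$ embeds in $A_j=G_j'\backslash H_j$ for $j=1,2$, and we obtain a crossing $X$.

The homomorphism $\pi_1X=G_1'*_{G_0}G_2'\to\Gamma$ comes with an equivariant map $\widetilde X\to\HH^n$, which is isometric on each lift of $A_1$ or $A_2$. A geodesic of $\widetilde X$ is sent to a broken geodesic. Its corners lie on translates of $H_0$, and all of its segments, apart from the first and last, have length at least $\ell$. At a corner, the component of the velocity tangent to the translate of $H_0$ is continuous, while the incoming and outgoing normal components are orthogonal. So the interior angle is at least $\pi/2$.

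For $\ell$ large, such broken geodesics are uniform quasi-geodesics (compare \cite{BC}). Thus $\widetilde X\to\HH^n$ is a quasi-isometric embedding. Since $\pi_1X$ is torsion-free, $\pi_1X\to\Gamma$ is injective, and its image is convex cocompact. \qed

\section{Double crossings}

\begin{lem}\label{lemDouble}
For each $2\leq k\leq n-1$ there is a compact locally $\CAT(-1)$ space $Y_k$ with the following properties.

(1) $Y_k$ is obtained by gluing two closed connected oriented $k$-manifolds $B_1,B_2$ along two disjoint closed connected oriented hypersurfaces $\Sigma_1,\Sigma_2$.

(2) $B_j\setminus(\Sigma_1\cup\Sigma_2)$ is connected for $j=1,2$.

(3) $\pi_1Y_k$ is isomorphic to a quasiconvex subgroup of $\Gamma_1$.
\end{lem}

\begin{proof}
Let $X=A_1\cup_\Sigma A_2$ be given by Proposition~\ref{propCrossing}. Cutting $A_j$ along $\Sigma$ leaves one or two pieces. For each piece $P$, the subgroup $\pi_1\Sigma$ has infinite index in $\pi_1P$. Indeed, $\widetilde P$ is an intersection of half-spaces of $\HH^k$. If the index were finite, $\widetilde P$ would lie within bounded distance of one of its bounding hyperplanes. It would then have no other bounding hyperplane and would be a half-space, which is absurd.

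The subgroup $\pi_1\Sigma$ is quasiconvex, hence separable. So there is a finite quotient of $\Gamma_1$ in which, for each of the (at most four) pieces $P$, the image of $\pi_1\Sigma$ has index at least three in the image of $\pi_1P$. Let $B_j\to A_j$ and $\widehat\Sigma\to\Sigma$ be the connected regular covers defined by the kernel. Each component of the preimage of $\Sigma$ in $B_j$ is isomorphic to $\widehat\Sigma$ as a cover of $\Sigma$.

Suppose that there are $\nu$ such components in $B_j$. Then at most $\nu/3$ complementary regions lie over each piece $P$. So the dual graph has $\nu$ edges and at most $2\nu/3$ vertices, and its first Betti number is at least two. Two edges outside a spanning tree give two components $\Sigma_1,\Sigma_2$ with connected complement in $B_j$.

Glue $B_1$ to $B_2$ along these components by isomorphisms of covers of $\Sigma$. The resulting space $Y_k$ satisfies (1) and (2). It maps to $X$ by a local isometry, so (3) follows from Lemma~\ref{lemLocIso}.
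\end{proof}

\section{The complex $Y$}

\begin{nota}
Set
$$Y=Y_2\vee\dots\vee Y_{n-1}\vee S^1\vee S^1,$$
where the wedge point of $Y_k$ lies off $\Sigma_1\cup\Sigma_2$. This is a finite aspherical complex.
\end{nota}

\begin{prop}\label{propY}
There are an oriented finite cover $M_0$ of $M$ and maps $\iota:Y\to M_0$ and $r:M_0\to Y$ such that $r\circ\iota$ is homotopic to the identity.
\end{prop}

\begin{proof}
Let $Q$ and $Q'$ be quasiconvex subgroups of $\Gamma_1$ of cohomological dimension less than $n$. They are not cocompact, so they have non-empty domains of discontinuity in $\partial\HH^n$. In the domain of $Q$, choose a closed round ball $D$ that is disjoint from all of its other $Q$-translates. Choose $D'$ for $Q'$ in the same way.

Some element of $\Gamma_1$ has its attracting fixed point in the interior of $D$ and its repelling fixed point in the interior of $D'$. For a high power $g$ of this element, the interiors of $D$ and $gD'$ cover $\partial\HH^n$. By Klein's combination theorem (see \cite{Maskit}, \cite{BC}), the groups $Q$ and $gQ'g^{-1}$ generate their free product, and it is convex cocompact. It again has cohomological dimension less than $n$.

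Apply this repeatedly to the groups $\pi_1Y_k$ and to two infinite cyclic subgroups. We find that $\pi_1Y$ embeds as a quasiconvex subgroup of $\Gamma_1$. By Theorem~\ref{thmRetract} it is a retract of a finite index subgroup $\Gamma_0$. Put $M_0=\Gamma_0\backslash\HH^n$. Since $Y$ and $M_0$ are aspherical, the inclusion and the retraction are induced by maps $\iota$ and $r$ with the required property.
\end{proof}

\chapter{The Reduction Theorem}

We now attach a cover of $M_0$ to any five permutations of a finite set, and relate its spectrum to a matrix. From here on, $C$ denotes a constant that depends only on the choices made for $M$, and not on the permutations. Its value may change from line to line.

\section{Covers defined by permutations}\label{secCovers}

Let $\rose$ be a wedge of five oriented circles labelled $a,b,c,s,t$. We define a map $\theta:Y\to\rose$. The two circles of $Y$ are sent to $s$ and $t$.

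On $Y_k$ we proceed as follows. Let $P_j$ be the compact connected manifold obtained by cutting $B_j$ along $\Sigma_1\cup\Sigma_2$. It has four boundary components $\Sigma_{ij}^{\pm}$, where $i=1,2$. The sign is $+$ when the boundary orientation agrees with the orientation of $\Sigma_i$. Choose disjoint collars of these components which miss the wedge point, and send everything outside the open collars to the vertex of $\rose$. Send each segment of the collar of $\Sigma_{ij}^\pm$, traversed from the inside of $P_j$ towards $\Sigma_i$, to the loop $g_{ij}^\pm$, where
\begin{equation}\label{eqLabels}
(g_{ij}^+,\,g_{ij}^-)=
\begin{cases}
(b,\,c), & \text{if } i=j=2,\\
(a,\,1), & \text{else.}
\end{cases}
\end{equation}
Here $1$ is the constant loop. The three collars labelled $1$ already connect $P_1,P_2,\Sigma_1,\Sigma_2$. Hence $\theta$, and with it $\theta\circ r$, is surjective on fundamental groups.

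\begin{nota}
Let $\Omega$ be a finite set with five permutations, also called $a,b,c,s,t$, which generate a transitive group. They define a cover of $\rose$ with vertex set $\Omega$, in which the lift of the circle $g$ that starts at $\omega$ ends at $g\omega$. Let $Y_\Omega\to Y$ and $M_\Omega\to M_0$ be its pull-backs by $\theta$ and by $\theta\circ r$. They are connected covers of degree $|\Omega|$.

Let $\CC\Omega$ be the vector space with basis $\Omega$, with the $\ell^1$-norm, and set
$$T=1-a+b-c:\ \CC\Omega\to\CC\Omega .$$
For a linear functional $f$ on $\CC\Omega$ set $\|f\|_\infty=\max_{\omega\in\Omega}|f(\omega)|$.
\end{nota}

Triangulate $Y$ so that the hypersurfaces $\Sigma_i$ and the wedge point are subcomplexes. After homotopies we may assume that $r$ is simplicial for a smooth triangulation of $M_0$, and that $\iota$ is simplicial on a subdivision of $Y$. All covers carry the lifted triangulations.

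\section{Statement of the theorem}

\begin{thm}\label{thmReduction}
Let $1\leq p\leq n-2$. For each $\Omega$ there is a linear map $x\mapsto z(x)$ from $\CC\Omega$ to the $p$-cycles of $M_\Omega$, defined over $\ZZ$, and for each linear functional $f$ on $\CC\Omega$ there is a $p$-cochain $v_f$ on $M_\Omega$, such that

(1) $\|z(x)\|_1\leq C\|x\|_1$;

(2) $z(Tx)$ is a boundary, and it bounds an integral chain if $x$ is integral;

(3) $\|\delta v_f\|_\infty\leq C\|f\circ T\|_\infty$;

(4) $|v_f(z(x))-f(x)|\leq C\|x\|_1\|f\circ T\|_\infty$.
\end{thm}

\section{Proof of the theorem}

\subsection{Part I: Cycles and cochains on $Y_\Omega$}

Put $k=p+1$ and work over the summand $Y_k$. The cover is trivial over $\Sigma_i$ and over $P_j$. Let $\Sigma_i(\omega)$ and $P_j(\omega)$ be the fundamental chains of the lifts indexed by $\omega$, where for $P_j$ the index is read outside the collars. Extend this notation linearly to $\CC\Omega$. By \eqref{eqLabels},
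\begin{equation}\label{eqBoundary}
\begin{split}
\partial P_1(x)&=\Sigma_1((a-1)x)+\Sigma_2((a-1)x),\\
\partial P_2(x)&=\Sigma_1((a-1)x)+\Sigma_2((b-c)x).
\end{split}
\end{equation}
Subtracting gives
\begin{equation}\label{eqT}
\Sigma_2(Tx)=\partial\left(P_2(x)-P_1(x)\right).
\end{equation}

Fix a positively oriented $p$-simplex $\tau_i$ in $\Sigma_i$ and a positively oriented $k$-simplex $\sigma_j$ in $P_j$. Since $P_j$ is connected, a path in its dual graph joins the copy of $\tau_i$ in $\Sigma_{ij}^\pm$ to $\sigma_j$. Count with signs the $p$-simplices that this path crosses. We obtain a $p$-cochain $u_{ij}^\pm$ on $P_j$ which is $1$ on that copy of $\tau_i$, which vanishes on the rest of $\partial P_j$, and whose coboundary is supported on $\sigma_j$.

Given $f$, put $f_1=-f$ and $f_2=f$. Define a $p$-cochain $u$ on $Y_\Omega$ by letting it equal
$$\sum_{i=1,2}\ \sum_{\pm}f_i(g_{ij}^\pm\omega)\,u_{ij}^\pm$$
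on the lift of $P_j$ indexed by $\omega$, and zero over the other wedge summands. These definitions agree on overlaps: on the lift of $\Sigma_i$ indexed by $\omega$, each of them gives $f_i(\omega)$ on $\tau_i$ and zero elsewhere. In particular
\begin{equation}\label{eqPairing}
u(\Sigma_1(x))=-f(x),\qquad u(\Sigma_2(x))=f(x).
\end{equation}
On a lift of $P_j$, the cochain $\delta u$ is supported on one simplex. Its value there is therefore $u(\partial P_j(\omega))$. By \eqref{eqBoundary} and \eqref{eqPairing}, this is $0$ for $j=1$ and $f(T\omega)$ for $j=2$. Hence
\begin{equation}\label{eqDeltaU}
\|\delta u\|_\infty=\|f\circ T\|_\infty .
\end{equation}

\subsection{Part II: Passage to $M_\Omega$}

By construction $r$ lifts to a map $\tilde r:M_\Omega\to Y_\Omega$. Fix, once and for all, a cellular homotopy from the identity of $Y$ to $r\circ\iota$, and lift it to a homotopy that starts at the identity of $Y_\Omega$. Since $M_\Omega$ is the pull-back of $Y_\Omega$ by $r$, the lifted homotopy ends at $\tilde r\circ\tilde\iota$ for a lift $\tilde\iota:Y_\Omega\to M_\Omega$ of $\iota$. On chains we obtain
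$$\tilde r_*\tilde\iota_*-1=\partial h+h\partial .$$
The maps $\tilde\iota_*$, $\tilde r_*$ and $h$ come from lifting fixed cellular maps of finite complexes. So their $\ell^1$ operator norms are bounded independently of $\Omega$. Set
$$z(x)=\tilde\iota_*\Sigma_2(x),\qquad v_f=\tilde r^*u .$$
Then (1) is clear, (2) follows from \eqref{eqT}, and (3) follows from \eqref{eqDeltaU}. Finally, since $\Sigma_2(x)$ is a cycle,
$$v_f(z(x))=u(\Sigma_2(x))+u(\partial h\Sigma_2(x))=f(x)+\delta u(h\Sigma_2(x)),$$
which gives (4). \qed

\section{Two criteria}

\begin{cor}\label{corEigen}
There is an $\epsilon_0>0$, independent of $\Omega$, with the following property. Suppose that $x\in\im T$, that $f(x)=1$, and that $\epsilon=\|x\|_1\|f\circ T\|_\infty$ is at most $\epsilon_0$. Then
$$\mu_p(M_\Omega)\leq C\,|\Omega|\,\epsilon^2\qquad\text{for all }1\leq p\leq n-2.$$
\end{cor}

\begin{proof}
The cycle $z(x)$ is a boundary. By Theorem~\ref{thmReduction} and Lemma~\ref{lemPeriods}(1),
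$$1-C\epsilon\leq|v_f(z(x))|\leq C\epsilon\left(1+\sqrt{\frac{|\Omega|\vol(M_0)}{\mu_p(M_\Omega)}}\right).$$
When $C\epsilon\leq1/4$ this gives the assertion.
\end{proof}

\begin{cor}\label{corNorm}
Let $x,y\in\CC\Omega$ be integral vectors and let $L$ be a positive integer with $y-Lx\in\im T$. Suppose that some $f$ satisfies $f\circ T=0$ and $f(x)\neq0$. Let $M'\to M_\Omega$ be a cover of degree $d$, and let $1\leq p\leq n-2$. Then every set of integral classes spanning $H^p(M',\RR)$ contains a class $\phi$ with
$$\|\phi\|_2\geq\frac{L}{C\,d\,\|y\|_1}.$$
\end{cor}

\begin{proof}
By Theorem~\ref{thmReduction}, $v_f$ is a cocycle and $v_f(z(x))=f(x)$. So $z(x)$ is non-zero in real homology, and $z(y)$ is homologous to $Lz(x)$ over $\RR$. The same is true of their full preimages $z'(x)$ and $z'(y)$ in $M'$, because the transfer is injective on real homology.

Some class $\phi$ in the given set does not vanish on the integral cycle $z'(x)$. Then $|\phi(z'(x))|\geq1$, and so $|\phi(z'(y))|\geq L$. Since $\|z'(y)\|_1\leq Cd\|y\|_1$, the result follows from Lemma~\ref{lemPeriods}(2).
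\end{proof}

\chapter{Exponentially Small Eigenvalues}

\section{Statement of the theorem}

\begin{thm}\label{thmMain}
Let $M$ satisfy Assumption~\ref{asM}. There are a finite cover $M_0$ of $M$, a constant $\kappa>0$, and for every sufficiently large integer $N$ a connected cover $M_N\to M_0$ of degree $12N$, with the following properties.

(1) $\mu_p(M_N)\leq e^{-\kappa\vol(M_N)}$ for all $1\leq p\leq n-2$.

(2) For all $1\leq p\leq n-2$, every set of integral classes spanning $H^p(M_N,\RR)$ contains a class of harmonic norm at least $e^{\kappa\vol(M_N)}$.

(3) $\mu_0(M_N)\geq\kappa$.
\end{thm}

\section{Proof of the theorem}\label{secMainProof}

Let $\Omega$ be the disjoint union of two copies of $\{1,\dots,N\}\times\ZZ/6\ZZ$, which we call \emph{blocks}. We call $j$ the \emph{level} of the point $(j,l)$. The permutations $a,b,c$ will preserve each block. The first block will give (1) and the second will give (2). The permutations $s,t$ do not enter $T$, and we use them to obtain transitivity and (3). We set $M_N=M_\Omega$.

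\subsection{Part I: The gap on functions}

Friedman's theorem \cite{Friedman} says that, with probability tending to one, the $4$-regular graph defined by two random permutations has second adjacency eigenvalue at most $2\sqrt3+\frac1{10}<4$. So for large $N$ we may choose $s$ and $t$ so that the graphs they define on $\Omega$ form a family of expanders. In particular the action is transitive, whatever $a,b,c$ may be.

Fix a finite generating set of $\pi_1M_0$ that contains preimages of $s$ and $t$. The Schreier graphs of the covers $M_N\to M_0$ are then expanders. By Brooks' theorem \cite{Brooks}, this is equivalent to a uniform positive lower bound for $\mu_0(M_N)$. This proves (3).

\subsection{Part II: The first block}

On either block define
$$a(j,l)=(j+1,l),\qquad J(j,l)=(j,l+1),$$
where level $N+1$ means level $1$. Let $\chi(l)=2\cos(\pi l/3)$. Its values are $2,1,-1,-2,-1,1$, and
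$$\chi(l+3)=-\chi(l),\qquad \chi(l)-\chi(l+1)+\chi(l+2)=0 .$$
Set $E_j=\sum_l\chi(l)\,(j,l)$. This is an integral vector with $\|E_j\|_1=8$. For numbers $w_1,\dots,w_N$, let $f_w$ be the functional which equals $w_j\chi(l)/12$ at $(j,l)$ and vanishes on the other block. Then $f_w(E_j)=w_j$, and
\begin{equation}\label{eqJ}
\begin{aligned}
J^3E_j&=-E_j, &\qquad (1-J+J^2)E_j&=0,\\
f_w\circ J^3&=-f_w, & f_w\circ(1-J+J^2)&=0 .
\end{aligned}
\end{equation}

On the first block put
$$(b,c)=\begin{cases}(1,\,J^3) & \text{on the levels } j<N,\\ (J^2,\,J) & \text{on level } N.\end{cases}$$
By \eqref{eqJ},
$$TE_j=3E_j-E_{j+1}\quad(j<N),\qquad TE_N=-E_1 .$$
Hence $E_1$, and then inductively each $E_j$, is the image under $T$ of an integral vector.

Take $x=E_N$ and $w_j=3^{j-N}$, so that $f_w(x)=1$. By \eqref{eqJ}, the value of $f_w\circ T$ at $(j,l)$ is $(3w_j-w_{j+1})\chi(l)/12=0$ when $j<N$, and it is $-w_1\chi(l)/12$ when $j=N$. Therefore
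\begin{equation}\label{eqEps}
\|x\|_1\|f_w\circ T\|_\infty=4\cdot3^{-N}.
\end{equation}
For large $N$, Corollary~\ref{corEigen} gives
\begin{equation}\label{eqNine}
\mu_p(M_N)\leq CN\,9^{-N}\qquad(1\leq p\leq n-2).
\end{equation}
Since $\vol(M_N)=12N\vol(M_0)$, this proves (1).

\subsection{Part III: The second block}

On the second block define $b$ and $c$ as above, with two changes. The permutation $b$ interchanges $(1,l)$ and $(2,l)$ for each $l$, and $c$ is the identity on level $1$. Now $T$ vanishes identically on level $1$, and
$$TE_2=E_1+2E_2-E_3,\qquad TE_j=3E_j-E_{j+1}\quad(3\leq j<N),\qquad TE_N=-E_1 .$$
It follows that $E_N-2\cdot3^{N-3}E_2\in\im T$.

Take $w_1=0$, $w_2=1$, and $w_j=2\cdot3^{j-3}$ for $j\geq3$. Then $w_1+2w_2-w_3=0$, and $3w_j-w_{j+1}=0$ for $3\leq j<N$. So \eqref{eqJ} gives $f_w\circ T=0$, while $f_w(E_2)=1$. Apply Corollary~\ref{corNorm} with $x=E_2$ and $y=E_N$. In any cover of $M_N$ of degree $d$, every set of integral classes spanning $H^p$ contains a class $\phi$ with
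\begin{equation}\label{eqThree}
\|\phi\|_2\geq\frac{3^N}{Cd}.
\end{equation}
The case $d=1$ proves (2). \qed

\section{Stable commutator length}\label{secScl}

For a null-homologous loop $\gamma$, the stable commutator length $\scl(\gamma)$ is the infimum of $g/m$ over all $m\geq 1$ and all singular orientable surfaces of genus $g$ with a single boundary component $\gamma^m$. Lipnowski and Stern \cite{LS} relate $\mu_1$ to the ratio of $\scl$ to length. In our examples the large ratio is already attained by a short loop.

\begin{cor}
For large $N$, the manifold $M_N$ contains a closed geodesic $\gamma$, of length at most $C$ and trivial in $H_1(M_N,\ZZ)$, with $\scl(\gamma)\geq3^N/C$.
\end{cor}

\begin{proof}
Take $p=1$, and take $x=E_N$ and $f=f_w$ from Part II of \S\ref{secMainProof}. The cycle $\Sigma_2(x)$ consists of six circles with bounded multiplicities. Since $c=J$ on level $N$, these circles are joined to one another by lifts of a fixed loop in $Y$. So $z(x)$ is the chain of a single edge loop of bounded length in $M_N$. It is trivial in integral homology by Theorem~\ref{thmReduction}(2).

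Let $\alpha=Wv_f$. By \eqref{eqWhitney}, \eqref{eqEps} and Theorem~\ref{thmReduction}, we have $\|d\alpha\|_\infty\leq C3^{-N}$ and $\int_{z(x)}\alpha=1+O(3^{-N})$. The edge loop projects to one of finitely many loops in $M_0$. Hence it is freely homotopic, through an annulus of bounded area, to a point or to a closed geodesic $\gamma$. By Stokes' theorem, for large $N$ only the second case can occur, and $|\int_\gamma\alpha|\geq1/2$.

A surface of genus $g$ bounding $\gamma^m$ can be straightened into $4g-1$ geodesic triangles, each of area less than $\pi$. Thus $m/2\leq4\pi g\|d\alpha\|_\infty$, and the corollary follows.
\end{proof}

\chapter{Cofinal Towers}\label{chTowers}

Since $\Gamma$ is residually finite, we may fix normal subgroups $\Lambda_1\supset\Lambda_2\supset\cdots$ of finite index in $\Gamma$ with trivial intersection. If $\Gamma^{(i)}\subset\Lambda_i$, then the injectivity radius of $M^{(i)}=\Gamma^{(i)}\backslash\HH^n$ tends to infinity. We write $V_i=\vol(M^{(i)})$ and $\Gamma^{(0)}=\Gamma$.

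\section{Towers with an almost exponential rate}

\begin{thm}\label{thmTower}
Let $M$ satisfy Assumption~\ref{asM}, and let $\psi$ be a positive function tending to infinity. There is a tower of oriented finite covers $M^{(i)}$ of $M$, with injectivity radius tending to infinity, such that for all $1\leq p\leq n-2$:

(1) $\mu_p(M^{(i)})\leq\exp(-V_i/\psi(V_i))$;

(2) every set of integral classes spanning $H^p(M^{(i)},\RR)$ contains a class of harmonic norm at least $\exp(V_i/\psi(V_i))$.
\end{thm}

\begin{proof}
Suppose that $\Gamma^{(i-1)}$ has been defined. Let $d_i$ be the index of $\Gamma^{(i-1)}\cap\Lambda_i$ in $\Gamma$, and set
$$\Gamma^{(i)}=\Gamma^{(i-1)}\cap\Lambda_i\cap\pi_1M_N,$$
with $N$ still to be chosen. Then $M^{(i)}$ covers $M_N$ with degree at most $d_i$, so $N/C\leq V_i\leq Cd_iN$. The number $d_i$ does not depend on $N$. For $N$ large we therefore have
$$V_i/\psi(V_i)\leq N,\qquad CN9^{-N}\leq e^{-N},\qquad 3^N/(Cd_i)\geq e^N .$$
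The theorem now follows from \eqref{eqNine} and \eqref{eqThree}.
\end{proof}

Let $n=3$. In the finite covers of a fixed closed hyperbolic three-manifold, the harmonic norm on $H^1$ is at most a constant multiple of the Gromov--Thurston norm of the dual class in $H_2$ \cite[Proposition 4.1]{BSV}. So the class dual to a surface of genus $g$ has harmonic norm at most $Cg$. Apply Theorem~\ref{thmTower}(2) with $\psi/2$ in place of $\psi$, and discard finitely many terms of the tower. This gives the second corollary of the introduction. In the same way, Theorem~\ref{thmMain}(2) shows that surfaces spanning $H_2(M_N,\RR)$ must include one of genus at least $e^{\kappa\vol(M_N)}/C$.

\section{Regular covers}

For regular covers we let $\Omega$ be a finite Heisenberg group. In its standard representation $T$ becomes a weighted shift with slowly varying weights. Such matrices are known to have exponentially accurate approximate null vectors (see \cite{TC}), and the following lemma is an explicit instance.

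\begin{lem}\label{lemHeis}
For every sufficiently large multiple $m$ of four, there is a connected regular cover $M_m'\to M_0$ of degree $m^3$ with
$$\mu_p(M_m')\leq Cm^3\,2^{-m/4}\qquad(1\leq p\leq n-2).$$
\end{lem}

\begin{proof}
Let $G=\langle U,V\mid U^m=V^m=1,\ [U,V]\text{ is central}\rangle$, a group of order $m^3$. Take $\Omega=G$. Let $a,b,c$ be left multiplication by $U$, $UV$, $V^2$ respectively, and let $s=t=1$. The action is transitive, and the cover $M_m'=M_\Omega$ is regular. We have
$$T=1-U+UV-V^2=(1+V-U)(1-V).$$

Let $\zeta=e^{2\pi i/m}$. The group $G$ has an irreducible unitary representation on $\CC^m$, given on an orthonormal basis indexed modulo $m$ by $U\xi_j=\xi_{j+1}$ and $V\xi_j=\zeta^j\xi_j$. In this representation
$$T\xi_j=(1-\zeta^j)\left((1+\zeta^j)\xi_j-\xi_{j+1}\right).$$
In particular $T\xi_{m/2}=-2\xi_{m/2+1}$. Using $j=m/2+1,\dots,m-1$ in turn, we find that $\xi_m\in T\CC^m$.

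Define a linear functional $F$ on $\CC^m$ by
$$F(\xi_j)=\begin{cases}\displaystyle\prod_{l=j}^{m-1}(1+\zeta^l)^{-1}, & \text{if } 3m/4\leq j\leq m,\\[2mm] 0, & \text{if } 1\leq j<3m/4.\end{cases}$$
Then $F(\xi_m)=1$, and $F(T\xi_j)=0$ unless $j=3m/4-1$. (For $j=m$ this holds because $T\xi_m=0$.) Since $|1+\zeta^l|\geq\sqrt2$ for $3m/4\leq l<m$, we have $|F(T\xi_j)|\leq2\cdot2^{-m/8}$ for all $j$.

To pass to $\CC G$, consider the maps
$$I:\CC^m\to\CC G,\quad I\xi=\sum_{g\in G}\langle\xi,g\xi_m\rangle\,g,\qquad\qquad \Pi:\CC G\to\CC^m,\quad \Pi g=m^{-2}g\xi_m .$$
Both are $G$-equivariant, and $\Pi I=1$ by Schur orthogonality. Put $x=I\xi_m$ and $f=F\circ\Pi$. Then $x\in\im T$ and $f(x)=1$. Each $g\xi_m$ is a basis vector multiplied by a root of unity, and each basis vector occurs for $m^2$ elements $g$. Therefore $\|x\|_1=m^2$ and $\|f\circ T\|_\infty\leq2m^{-2}\,2^{-m/8}$. The lemma follows from Corollary~\ref{corEigen}.
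\end{proof}

\begin{thm}\label{thmRegular}
Let $M$ satisfy Assumption~\ref{asM}. There are a number $\delta>0$ and normal subgroups $\Gamma^{(1)}\supset\Gamma^{(2)}\supset\cdots$ of finite index in $\Gamma$, with trivial intersection, such that
$$\mu_p(M^{(i)})\leq\exp\left(-V_i^{\,\delta}\right)\qquad(1\leq p\leq n-2).$$
\end{thm}

\begin{proof}
Let $d_0$ be the degree of $M_0\to M$. The group $\pi_1M_m'$ is normal in $\pi_1M_0$, so it has at most $d_0$ conjugates in $\Gamma$. Their intersection $\Delta_m$ is normal in $\Gamma$, of index at most $(d_0m^3)^{d_0}$. Define inductively
$$\Gamma^{(i)}=\Gamma^{(i-1)}\cap\Lambda_i\cap\Delta_m,$$
where $m$ is a multiple of four that is large in terms of $\Gamma^{(i-1)}$ and $\Lambda_i$. Then $V_i\leq m^{3d_0+1}$. Since $M^{(i)}$ covers $M_m'$ and $\frac14\log2>\frac16$, Lemma~\ref{lemHeis} gives $\mu_p(M^{(i)})\leq e^{-m/6}$. For $m$ large this is at most $\exp(-V_i^{\,\delta})$, with $\delta=1/(3d_0+2)$.
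\end{proof}

\begin{rem}
Assumption~\ref{asM} was used only through Theorem~\ref{thmRetract} and Proposition~\ref{propCrossing}. Thus all of our results hold, for $p=1$, for any closed hyperbolic manifold that has virtually compact special fundamental group and contains an immersed closed totally geodesic three-manifold. On the other hand, our covers have positive first Betti number and are not constructed as congruence covers. They do not decide \eqref{eqPoly} for congruence covers or for covers with vanishing first Betti number, and they do not contradict the conjecture of \cite{BSV}.
\end{rem}

\begin{thebibliography}{AAGLZ24}

\bibitem[AAGLZ24]{AAGLZ}
A.~Abdurrahman, A.~Adve, V.~Giri, B.~Lowe, and J.~Zung, \emph{Hyperbolic 3-manifolds with uniform spectral gap for coclosed 1-forms}, arXiv:2404.19039.

\bibitem[Ago04]{AgolT}
I.~Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

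\bibitem[Ago13]{Agol}
I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves, and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[BC08]{BC}
M.~Baker and D.~Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. \textbf{1} (2008), 603--642.

\bibitem[BD17]{BD}
J.~F. Brock and N.~M. Dunfield, \emph{Norms on the cohomology of hyperbolic 3-manifolds}, Invent. Math. \textbf{210} (2017), 531--558.

\bibitem[BH99]{BH}
M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer-Verlag, Berlin, 1999.

\bibitem[BHW11]{BHW}
N.~Bergeron, F.~Haglund, and D.~T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. (2) \textbf{83} (2011), 431--448.

\bibitem[Bro86]{Brooks}
R.~Brooks, \emph{The spectral geometry of a tower of coverings}, J. Differential Geom. \textbf{23} (1986), 97--107.

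\bibitem[B\c{S}V16]{BSV}
N.~Bergeron, M.~H. \c{S}eng\"un, and A.~Venkatesh, \emph{Torsion homology growth and cycle complexity of arithmetic manifolds}, Duke Math. J. \textbf{165} (2016), 1629--1693; arXiv:1401.6989.

\bibitem[BV13]{BV}
N.~Bergeron and A.~Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013), 391--447.

\bibitem[Can96]{Canary}
R.~D. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology \textbf{35} (1996), 751--778.

\bibitem[CG06]{CG}
D.~Calegari and D.~Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006), 385--446.

\bibitem[CG20]{CGr}
M.~Chu and D.~Groves, \emph{Prescribed virtual homological torsion of 3-manifolds}, arXiv:2010.04271.

\bibitem[Fri08]{Friedman}
Joel Friedman, \emph{A proof of Alon's second eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc. \textbf{195} (2008), no.~910.

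\bibitem[HW08]{HW}
F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem[LL26]{LL}
F.~Lin and M.~Lipnowski, \emph{Coexact 1-form spectral gaps of hyperbolic rational homology spheres}, arXiv:2603.02093.

\bibitem[LS18]{LS}
M.~Lipnowski and M.~Stern, \emph{Geometry of the smallest 1-form Laplacian eigenvalue on hyperbolic manifolds}, Geom. Funct. Anal. \textbf{28} (2018), 1717--1755; arXiv:1611.03574.

\bibitem[Mas88]{Maskit}
B.~Maskit, \emph{Kleinian groups}, Springer-Verlag, Berlin, 1988.

\bibitem[Mor15]{Morris}
D.~Witte Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.

\bibitem[Rud21]{Rudd}
C.~G. Rudd, \emph{Stable isoperimetric ratios and the Hodge Laplacian of hyperbolic manifolds}, arXiv:2101.00301.

\bibitem[Sun15]{Sun}
H.~Sun, \emph{Virtual homological torsion of closed hyperbolic 3-manifolds}, J. Differential Geom. \textbf{100} (2015), 547--583; arXiv:1309.1511.

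\bibitem[TC04]{TC}
L.~N. Trefethen and S.~J. Chapman, \emph{Wave packet pseudomodes of twisted Toeplitz matrices}, Comm. Pure Appl. Math. \textbf{57} (2004), 1233--1264.

\bibitem[Whi57]{Whitney}
H.~Whitney, \emph{Geometric integration theory}, Princeton University Press, Princeton, 1957.

\end{thebibliography}

\end{document}
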